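\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}

\title[Growth of eigenfunctions in nonpositive curvature]{Polynomial growth of eigenfunctions and their geodesic restrictions on surfaces of nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the $O(\lambda^\epsilon)$ bounds expected of eigenfunctions on negatively curved surfaces can fail once the curvature is allowed to vanish along one closed geodesic. For each $r\geq2$ we construct a $C^r$ surface, negatively curved off such a geodesic, with exact eigenfunctions whose restrictions to it grow like $\lambda^{1/(3r+6)}$, up to a logarithm. For smooth metrics, any prescribed subpolynomial rate of growth is exceeded, and geodesic periods can decay arbitrarily slowly. The proof fixes the energy and uses the size of a conformal perturbation as the spectral parameter, which converts a long-lived wave into a single eigenfunction.
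\end{abstract}
\maketitle

\section{Introduction}\label{S:intro}
Let $(M,g)$ be a closed Riemannian surface. Throughout, $e_\lambda$ denotes a real valued function satisfying
\[
-\Delta_g e_\lambda=\lambda^2e_\lambda,\qquad \|e_\lambda\|_{L^2(M)}=1 .
\]
The concentration of $e_\lambda$ as $\lambda\to\infty$ is commonly measured by its $L^p$ norms, on $M$ or along curves. The universal bounds on $M$ are due to Sogge \cite{Sogge}. For a geodesic segment $\gamma$ of unit length, Burq, G\'erard and Tzvetkov \cite{BGT} proved that
\begin{equation}\label{universal}
\|e_\lambda\|_{L^p(\gamma)}\lesssim\lambda^{\max(\frac14,\frac12-\frac1p)},\qquad 2\leq p\leq\infty .
\end{equation}
Spherical harmonics saturate these estimates.

When the curvature is nonpositive, one gains a power of $\log\lambda$. This goes back to B\'erard \cite{Berard} for $p=\infty$. For \eqref{universal} it was shown by Chen \cite{Chen} when $p>4$, and by Blair and Sogge \cite{BS} when $p<4$. At the critical exponent, following Chen and Sogge \cite{CS} and Xi and Zhang \cite{XZ}, Blair \cite{Blair} obtained
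\begin{equation}\label{blair}
\|e_\lambda\|_{L^4(\gamma)}\lesssim\lambda^{\frac14}(\log\lambda)^{-\frac14}.
\end{equation}
These results also hold for spectral clusters of width $1/\log\lambda$, and the logarithm comes from the time for which the wave kernel can be controlled.

Exact eigenfunctions are expected to be far smaller. Sarnak's conjecture \cite{Sarnak}, \cite{IS} asserts that on a negatively curved surface
\begin{equation}\label{lindelof}
\|e_\lambda\|_{L^\infty(M)}\lesssim_\epsilon\lambda^\epsilon\qquad\text{for every }\epsilon>0,
\end{equation}
and the random wave model suggests the rate $\sqrt{\log\lambda}$. On flat two dimensional tori, \eqref{lindelof} follows from the divisor bound. It is thus natural to ask if \eqref{lindelof} is the truth for all the surfaces covered by \eqref{blair}.

In three dimensions, Rudnick and Sarnak \cite{RS} found polynomial growth on arithmetic hyperbolic manifolds. We know of no previous example of polynomial growth on a closed surface of nonpositive curvature. The closest results concern surfaces containing a flat cylinder. Donnelly \cite{Donnelly} studied the bouncing ball quasimodes on such a cylinder, and Hassell and Hillairet \cite[Appendix]{Hassell} used them to produce exact eigenfunctions which do not equidistribute; see also \cite{LL} for stadia. Those quasimodes fill a fixed open set and are uniformly bounded.

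The purpose of this work is to answer the question in the negative. It is enough for the curvature to vanish on a single closed geodesic. In the following statements, $M$ is any closed orientable surface of genus at least two.

\begin{theorem}\label{T:finite}
Let $r\geq2$ be an integer and $\sigma=\frac1{3r+6}$. There are a $C^r$ metric $g$ on $M$ and a simple closed geodesic $\gamma$ such that $g$ is smooth and negatively curved on $M\setminus\gamma$, and the following holds. There is a sequence of eigenfunctions with $\lambda\to\infty$ such that, for every nontrivial segment $\gamma'\subset\gamma$ and all large $\lambda$ in the sequence,
\begin{align}
\|e_\lambda\|_{L^p(\gamma')}&\gtrsim\frac{\lambda^\sigma}{\sqrt{\log\lambda}}, &&1\leq p\leq\infty,\label{mainrestr}\\
\|e_\lambda\|_{L^p(M)}&\gtrsim\Big(\frac{\lambda^\sigma}{\sqrt{\log\lambda}}\Big)^{1-\frac2p}, &&2\leq p\leq\infty.\label{mainLp}
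\end{align}
Along a second sequence, $\|e_\lambda\|_{L^1(M)}\leq\lambda^{-3\sigma/4}\log\lambda$.
\end{theorem}

For smooth metrics, no fixed subpolynomial function is an upper bound.

\begin{theorem}\label{T:smooth}
Let $\omega:[1,\infty)\to[1,\infty)$ satisfy $\omega(\lambda)=O(\lambda^\epsilon)$ for every $\epsilon>0$. There are a smooth metric on $M$, negatively curved off a simple closed geodesic $\gamma$, and a sequence of eigenfunctions with $\lambda\to\infty$, such that
\[
\|e_\lambda\|_{L^1(\gamma')}/\omega(\lambda)\to\infty
\]
for every nontrivial segment $\gamma'\subset\gamma$.
\end{theorem}

The construction also applies to integrals of $e_\lambda$ over geodesics against a smooth cutoff. These are $O(1)$ on any surface \cite{Zelditch} and $o(1)$ in negative curvature \cite{CSperiod}. Sogge, Xi and Zhang \cite{SXZ} improved this to $O((\log\lambda)^{-1/2})$ for nonpositive curvature which vanishes to finite order in an averaged sense. Without the latter hypothesis there is no rate at all, even when only one closed geodesic is flat.

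\begin{theorem}\label{T:periods}
Let $\omega(\lambda)>0$ tend to $0$ as $\lambda\to\infty$. There are a smooth metric on $M$, negatively curved off a simple closed geodesic, a geodesic segment $\beta$, and $\phi\in C_0^\infty(\beta)$, such that
\[
\Big|\int_\beta\phi\,e_\lambda\,ds\Big|\geq\omega(\lambda)
\]
along a sequence of eigenfunctions with $\lambda\to\infty$.
\end{theorem}

In strictly negative curvature, we find that the constant in \eqref{lindelof} cannot be uniform over families of metrics which are precompact in $C^r$, however large $r$ is.

\begin{corollary}\label{C:uniform}
Let $r$ and $\sigma$ be as in Theorem \ref{T:finite}. There is a sequence of smooth, strictly negatively curved metrics $h_i$, converging in $C^r$ to a Riemannian metric, and eigenfunctions of $h_i$ of frequency $\lambda_i\to\infty$ whose sup norms are $\gtrsim\lambda_i^\sigma/\sqrt{\log\lambda_i}$.
\end{corollary}

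We stress what is not proved. These results do not disprove Sarnak's conjecture, since the metrics in the theorems have zero curvature on $\gamma$. They do not decide whether the logarithm in \eqref{blair} can be replaced by a power of $\lambda$ for exact eigenfunctions. We also do not know if $\sigma$ is optimal, or if a fixed power of growth is possible for smooth metrics.

Informally, the mechanism is as follows. On a flat cylinder $|x|\leq w$, the function $\cos(\pi x/2w)\cos m\theta$ solves the eigenvalue equation. If the curvature is negative beyond the cylinder, a geodesic which reaches the edge leaves it. A wave, however, is almost totally reflected when the geometry changes over a length $a$ much smaller than $w$. This is the ``quantum reflection'' of the physics literature \cite{FT}. A bound in $C^r$ permits $a\approx m^{-2/(r+2)}$, and the wave then outlives the Heisenberg time once $w\gg a^{1/3}$.

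The main issue is to obtain one eigenfunction from this wave, since we cannot rule out clustering in the spectrum of the rest of the surface. As in \cite{Hassell}, we vary the metric. Here the energy is held fixed and the size of the perturbation becomes the eigenvalue, as in the Birman--Schwinger principle and in spectral averaging \cite{SW}. The eigenfunctions of the different metrics then form one orthonormal system, and Parseval's identity gives the required estimates.

In \S\ref{S:reductions}, we reduce Theorems \ref{T:finite} and \ref{T:smooth} to a proposition about a single perturbation. That proposition is proved in \S\ref{S:variation}. Finally, \S\ref{S:periods} treats periods.

\subsection*{Notation}
We write $A\lesssim B$ if $A\leq CB$ with $C$ independent of the frequency, and $A\approx B$ if $A\lesssim B\lesssim A$. The Gauss curvature is denoted by $K$. All $C^N$ norms are taken with respect to one fixed smooth metric.

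\section{Preliminary reductions}\label{S:reductions}
Give $M$ a hyperbolic metric, and fix a simple closed geodesic $\gamma$ and a closed collar $\CC$ around it. Let $\theta\in\RR/2\pi\ZZ$ be the angular coordinate on $\CC$. We call a smooth metric $g$ \emph{admissible of width} $b\in(0,1]$ if
\begin{enumerate}
\item on $\CC$ it has the form $dx^2+f(x)^2d\theta^2$, with $\gamma=\{x=0\}$;
\item the cylinder $\{|x|\leq b\}$ lies in the interior of $\CC$, and $f=1$ there;
\item $K<0$ outside this cylinder.
\end{enumerate}
Since $f''=-Kf\geq0$, we then have $xf'(x)\geq0$ on $\CC$.

Admissible metrics exist. For the hyperbolic metric, $f$ is a multiple of $\cosh x$. Fix a small $x_1\leq 1$, and replace $\cosh x$ on $[-x_1,x_1]$ by a smooth even function which agrees with it near $\pm x_1$, is constant on a short interval about $0$, and has positive second derivative elsewhere. This function is at least $\cosh x_1-x_1\sinh x_1>0$. Now rescale so that $\gamma$ has length $2\pi$.

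The next proposition is the inductive step in all three theorems.

\begin{proposition}\label{P:step}
Let $g$ be admissible of width $b$. Let $N\geq r\geq2$ be integers, $\sigma=\frac1{3r+6}$, $\epsilon>0$, and let $Q\subset M\setminus\gamma$ be compact. There are $w_0\in(0,b/8]$, $m_0$ and $C$ with the following property. Suppose that $m\geq m_0$ is an integer, that $m^{-2\sigma}\leq w\leq w_0$, and that
\[
E=m^2+k^2,\qquad k=\frac{\pi}{2w},
\]
is not an eigenvalue of $-\Delta_g$. Then there is a smooth function $\rho>0$, equal to $1$ for $|x|\leq w$, such that:
\begin{enumerate}
\item[(a)] $\rho g$ is admissible of width $w$, and
\[
\|\rho-1\|_{C^r(M)}+\|\rho-1\|_{C^N(Q)}\leq\epsilon ;
\]
\item[(b)] $E$ is a simple eigenvalue of $-\Delta_{\rho g}$, with a real eigenfunction $u=U+v$, where for some $\theta_0$
\begin{gather}
U=(\pi w)^{-\frac12}\,\mathbf 1_{\{|x|\leq w\}}\cos(kx)\cos(m\theta-\theta_0),\label{profile}\\
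\|v\|_{L^2(M)}^2+\|v\|^2_{L^2(\gamma)}\leq C\,m^{-6\sigma}w^{-3}.\label{error}
\end{gather}
\end{enumerate}
\end{proposition}

Note that $\|U\|_{L^2(M)}=1$. For each $m$, the spectral condition excludes only finitely many $w$, so we will not mention it again when choosing $w$. We prove the proposition in \S\ref{S:variation}.

We also use the following standard stability property. If $E$ is a simple eigenvalue for a smooth metric $h$, and $\rho\to1$ uniformly, then $\rho h$ has an eigenvalue tending to $E$, with a normalized eigenfunction converging uniformly to that of $h$. Indeed, the equation is $-\Delta_hu=E'\rho u$. The eigenvalues converge by the min-max principle. The eigenfunctions are bounded in $H^2$, which embeds compactly in $C^0$, and simplicity identifies the limit up to sign.

\subsection{Conclusion of the proof of Theorems \ref{T:finite} and \ref{T:smooth}}\label{SS:iteration}
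Start with an admissible metric $g_1$. We apply Proposition \ref{P:step} repeatedly. At the $i$th stage it produces, from $g_i$ of width $b_i$, a metric $g_{i+1}$ of width $b_{i+1}=w_i\leq b_i/8$, an integer $m_i$, and an eigenfunction $u_i=U_i+v_i$. The flat cylinders are nested and their coordinates agree. Put $Q_1=\emptyset$ and $Q_i=M\setminus\{|x|<2b_i\}$ for $i\geq2$. These compact sets exhaust $M\setminus\gamma$, and $g_i$ is negatively curved on $Q_i$.

Let $\tau_1>0$ be small. Once the $i$th stage is complete, choose $\tau_{i+1}\leq\tau_i$ so that every $C^2$ metric conformal to $g_{i+1}$, and within $\tau_{i+1}$ of it in $C^2$, has two properties. First, it is negatively curved on $Q_{i+1}$. Second, it has an eigenfunction $e_{\lambda_i}$ with
\begin{equation}\label{persist}
|\lambda_i-m_i|\leq1,\qquad
\Big\|e_{\lambda_i}-\frac{u_i}{\|u_i\|_{L^2(M,g_{i+1})}}\Big\|_{L^\infty(M)}\leq\frac1{m_i}.
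\end{equation}
This is possible by the stability property, as $\sqrt E-m\to0$ when $m\to\infty$.

At the $i$th stage we use regularities $N_i\geq r_i\geq 2$, the set $Q_i$, and $\epsilon$ so small that
\[
\|g_{i+1}-g_i\|_{C^{r_i}(M)}+\|g_{i+1}-g_i\|_{C^{N_i}(Q_i)}\leq2^{-i}\tau_i .
\]
For Theorem \ref{T:finite} take $r_i=r$ and $N_i=r+i$. For Theorem \ref{T:smooth} take $r_i=N_i=i+1$. Then $g_i$ converges to a metric $g$, which is $C^r$ and smooth off $\gamma$ in the first case, and smooth in the second. The curve $\gamma$ is a geodesic of $g$. Since $g$ is within $\tau_i$ of $g_i$ for each $i$, it is negatively curved on $M\setminus\gamma$, and it has eigenfunctions satisfying \eqref{persist} for every $i$.

It remains to choose $m_i$ and $w_i$. We do this after the constant $C$ of the $i$th stage has been fixed, and we take $m_i\to\infty$.

For Theorem \ref{T:finite} and odd $i$, take $w_i$ between $m_i^{-2\sigma}\log m_i$ and twice that number. The right side of \eqref{error} is at most $C(\log m_i)^{-3}$, which is less than $1/i$ for large $m_i$. Hence $\|u_i\|_{L^2}\to1$, and \eqref{profile} and \eqref{persist} give
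\begin{equation}\label{ongamma}
\|e_{\lambda_i}\|_{L^1(\gamma')}=\Big(\frac2\pi|\gamma'|+o(1)\Big)(\pi w_i)^{-\frac12}.
\end{equation}
This implies \eqref{mainrestr}. Moreover, all but $o(1)$ of the $L^2$ mass of $e_{\lambda_i}$ lies in $\{|x|\leq w_i\}$, a set of area $O(w_i)$. So \eqref{mainLp} follows from H\"older's inequality.

For even $i$, take $w_i$ between $m_i^{-3\sigma/2}$ and twice that number, with $m_i$ so large that $C\leq\log m_i$. Then
\[
\|e_{\lambda_i}\|_{L^1(M)}\lesssim w_i^{\frac12}+\|v_i\|_{L^2(M)}+m_i^{-1}\lesssim m_i^{-3\sigma/4}\sqrt{\log m_i},
\]
which gives the second sequence.

For Theorem \ref{T:smooth}, make the first of these choices at every stage, with $\sigma_i=1/(3r_i+6)$. Take $m_i$ so large that also $m_i^{\sigma_i}/\log m_i\geq i\,\omega(\lambda)$ whenever $|\lambda-m_i|\leq1$. The conclusion follows from \eqref{ongamma}.

Finally, we prove Corollary \ref{C:uniform}. Consider $g_{i+1}$ at an odd stage in the proof of Theorem \ref{T:finite}. Let $\chi(x)$ be supported in the interior of $\CC$ and equal to $1$ near the flat cylinder. Where $\chi=1$ we have $\Delta(x^2)=2+2xf'/f\geq2$. Thus $h_i=e^{s\chi x^2}g_{i+1}$ is strictly negatively curved for small $s>0$. If $s$ is small enough, then $h_i$ is within $\min(\tau_{i+1},1/i)$ of $g_{i+1}$ in $C^r$, so \eqref{persist} and \eqref{ongamma} hold for $h_i$. \qed

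\section{The variation through conformal metrics}\label{S:variation}
We now prove Proposition \ref{P:step}. In this section $\Delta=\Delta_g$, and integrals over $M$ are taken with respect to the area of $g$. Implicit constants may depend on $g,r,N,Q,\epsilon$, but not on $m$ or $w$. Choose $w_0\leq b/8$ so that $Q$ is disjoint from $\{|x|<2w_0\}$, and set
\[
a=E^{-\frac1{r+2}} .
\]
For large $m$ we have
\begin{equation}\label{scales}
k^2\leq m,\qquad E\approx m^2,\qquad a\leq m^{-6\sigma}\leq w,\qquad ka\leq 2m^{-4\sigma}.
\end{equation}

Define $p(Y)=Y^re^{-1/Y}$ for $Y>0$ and $p(Y)=0$ for $Y\leq0$, and put $P(y)=a^rp(y/a)$. This function is smooth. For $y>0$ it satisfies
\begin{equation}\label{Pbounds}
P(y)\leq y^r,\qquad |P^{(l)}(y)|\lesssim_l(a+y)^{r-l},\qquad P(y)\approx y^r\ \text{ if }y\gtrsim a.
\end{equation}
Fix $b'>b$ and a cutoff $0\leq\chi(x)\leq1$, supported in the interior of $\CC$ and equal to $1$ for $|x|\leq b'$. Let
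\[
V=\chi(x)P(|x|-w)+1-\chi(x)+W .
\]
Here $W\in C_0^\infty(M\setminus\CC)$ satisfies $\|W\|_{C^N}<\frac12$ and will be chosen in Lemma \ref{L:simple}. The function $V$ vanishes for $|x|\leq w$ and is positive elsewhere. By \eqref{Pbounds},
\begin{equation}\label{Vbounds}
\|V\|_{C^r(M)}+\|V\|_{C^N(Q)}\lesssim1,\qquad V\gtrsim1\ \text{ outside }\{|x|\leq b/4\}.
\end{equation}

\begin{lemma}\label{L:curvature}
There is $\delta\in(0,1]$, independent of $m,w,W$, such that $\delta V\leq\frac12$ and $\rho=1+tV$ satisfies part (a) of Proposition \ref{P:step} for all $0<t\leq\delta$.
\end{lemma}
\begin{proof}
The bounds on $\rho-1$ follow from \eqref{Vbounds}, and $\rho$ depends only on $x$ in $\CC$. The curvature of $\rho g$ is $\rho^{-1}(K-\frac12\Delta\log\rho)$. Outside $\{|x|<b'\}$ we have $K\leq-c<0$ and $|\Delta\log\rho|\lesssim t$, so this is negative for small $t$.

Suppose that $w<|x|\leq b'$, and write $y=|x|-w$. Direct calculation gives
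\[
P'=y^{-2}P\,(ry+a),\qquad P''=y^{-4}P\,\big((r^2-r)y^2+(2r-2)ay+a^2\big).
\]
Since $r\geq2$, it follows that $P''>0$ and $(P')^2\leq2PP''$. Also $\Delta V\geq P''$, because $xf'\geq0$. Therefore
\[
\Delta\log\rho=t\,\frac{(1+tV)\Delta V-t|\nabla V|^2}{\rho^2}\geq t\,\frac{(1-tP)P''}{\rho^2}>0 .
\]
As $K\leq0$, the new curvature is negative here as well.
\end{proof}

We fix this $\delta$ from now on.

\subsection{The eigenvalue problem at fixed energy}
In two dimensions $\Delta_{\rho g}=\rho^{-1}\Delta$. Hence $u$ is an eigenfunction of $(1+tV)g$ with eigenvalue $E$ precisely when
\begin{equation}\label{pencil}
(-\Delta-E)u=tEVu .
\end{equation}
Since $E$ is not an eigenvalue of $-\Delta$, the operator
\[
T=E\,V^{\frac12}(-\Delta-E)^{-1}V^{\frac12}
\]
is compact and self-adjoint on $L^2(M)$. For $t\neq0$, the map $u\mapsto V^{1/2}u$ is a bijection from the solutions of \eqref{pencil} to the solutions of $TF=t^{-1}F$. Its inverse is $F\mapsto tE(-\Delta-E)^{-1}V^{1/2}F$. The spectral theorem therefore provides real solutions $u_j$ of \eqref{pencil}, with $t=t_j$, such that
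\begin{equation}\label{orthonormal}
\int_MVu_ju_l=\delta_{jl},
\end{equation}
and the $V^{1/2}u_j$ span the closure of the range of $T$. Let
\[
J=\{j:\ \delta/3\leq t_j\leq\delta\}.
\]
The genericity argument in the next lemma is that of Uhlenbeck \cite{Uhlenbeck}.

\begin{lemma}\label{L:simple}
We have $\#J\lesssim E$. Moreover, $W$ can be chosen so that the $t_j$ with $j\in J$ are distinct.
\end{lemma}
\begin{proof}
If $u=\sum_{j\in J}c_ju_j$, then \eqref{pencil} and \eqref{orthonormal} give
\[
\int_M\big(|\nabla u|^2-Eu^2\big)=E\sum_{j\in J} t_jc_j^2\leq\delta E\int_MVu^2\leq E\int_Mu^2 .
\]
By the min-max principle, $\#J$ is at most the number of eigenvalues of $-\Delta$ in $[0,2E]$. This is $O(E)$ by Weyl's law.

Choose a compact interval $I\subset(0,\infty)$ containing $[\delta/3,\delta]$ whose endpoints are not among the $t_j$ for $W=0$. For $W$ in a small open ball of the $C^N$ norm, the number of $t_j$ in $I$ is constant. Pick $W$ in this ball to maximize the number of distinct values.

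Suppose that $t_j=t_l=t\in I$ with $j\neq l$. By unique continuation, there is $W'\in C_0^\infty(M\setminus\CC)$ with $\int W'u_ju_l\neq0$. Replacing $V$ by $V+sW'$ makes $T$ an analytic self-adjoint family in $s$. On the $t^{-1}$ eigenspace, its derivative at $s=0$ has the matrix $(t^{-1}\int W'u_iu_{i'})_{i,i'}$, which is not scalar. So the eigenvalue splits for small $s\neq0$ (see \cite[Ch.~VII]{Kato}), while distinct eigenvalues remain distinct. This contradicts maximality.
\end{proof}

On the cylinder $\{|x|\leq b\}$, which is flat for $g$, write $u_j=\sum_nu_{j,n}(x)e^{in\theta}$. Then
\begin{equation}\label{ode}
-u_{j,n}''+(n^2-E)u_{j,n}=t_jEVu_{j,n}.
\end{equation}
In particular,
\[
u_{j,m}(x)=\alpha_j\cos kx+\beta_j\sin kx\qquad\text{for }|x|\leq w .
\]
Define the resonant part of $u_j$ by
\[
U_j=\mathbf 1_{\{|x|\leq w\}}\cos(kx)\,2\,\mathrm{Re}\,(\alpha_je^{im\theta}),
\qquad\text{so that}\qquad\|U_j\|_{L^2(M)}^2=4\pi w|\alpha_j|^2 .
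\]
The next two lemmas give a lower bound for this part and an upper bound for the remainder, on average over $J$.

\begin{lemma}\label{L:lower}
For large $m$, we have $\sum_{j\in J}|\alpha_j|^2\gtrsim Ew^2/a$.
\end{lemma}

\begin{lemma}\label{L:upper}
For large $m$, uniformly for $|x|\leq b/4$,
\[
\sum_{j\in J}\int_0^{2\pi}|(u_j-U_j)(x,\theta)|^2\,d\theta\lesssim E .
\]
\end{lemma}

Assuming these, we finish the proof of Proposition \ref{P:step}. Outside $\{|x|\leq b/4\}$ we have $U_j=0$ and $V\gtrsim1$. By \eqref{orthonormal}, that region contributes $O(\#J)=O(E)$ to $\sum_J\|u_j-U_j\|_{L^2(M)}^2$. Hence
\[
\sum_{j\in J}\Big(\|u_j-U_j\|_{L^2(M)}^2+\|u_j-U_j\|_{L^2(\gamma)}^2\Big)\lesssim E\lesssim\frac a{w^3}\sum_{j\in J}\|U_j\|_{L^2(M)}^2 .
\]
So for some $j\in J$ with $U_j\neq0$, the summand on the left is $O(aw^{-3})\|U_j\|_{L^2(M)}^2$. Take $\rho=1+t_jV$ and $u=u_j/\|U_j\|_{L^2(M)}$. Then \eqref{profile} holds, and \eqref{error} follows from \eqref{scales}. Part (a) is Lemma \ref{L:curvature}, and the eigenvalue $E$ is simple by Lemma \ref{L:simple}.

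\subsection{Proof of Lemma \ref{L:lower}}
We test the $u_j$ against a wave packet at distance about $a$ from the edge $|x|=w$. Let $t_0=2\delta/3$. We first find a nonzero real $\Psi\in C_0^\infty((1,\infty))$, independent of $m$ and $w$, with
\begin{equation}\label{packet}
\int p^{-1}|\Psi''+t_0p\Psi|^2\,dY\leq\frac{t_0^2}{32}\int p\Psi^2\,dY .
\end{equation}
Fix a nonzero real $\zeta\in C_0^\infty((-1,1))$ and let
\[
\Psi(Y)=\zeta(Y-Y_0)\cos\big(\sqrt{t_0p(Y_0)}\,Y\big).
\]
As $Y_0\to\infty$, we have $\Psi''+t_0p\Psi=O(Y_0^{r-1})$, since $r\geq2$. The left side of \eqref{packet} is then $O(Y_0^{r-2})$, while the right side is $\approx Y_0^r$. So \eqref{packet} holds for a fixed large $Y_0$.

Write $Y=(|x|-w)/a$ and define $F=\Psi(Y)\cos m\theta$. For large $m$, this is supported in the flat cylinder of $g$, where $EV=a^{-2}p(Y)$. Thus
\[
(-\Delta-E)F=EV(t_0F+H),\qquad H=-\frac{\Psi''+t_0p\Psi+(ka)^2\Psi}{p}\,\cos m\theta .
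\]
Since $ka\to0$, \eqref{packet} shows that for large $m$
\[
\int_MVH^2\leq\frac{t_0^2}{16}\int_MVF^2,\qquad\int_MVF^2\approx a^{r+1}.
\]

We have $V^{1/2}F=T(V^{1/2}(t_0F+H))$, so $V^{1/2}F$ is in the range of $T$. Parseval's identity gives $\sum_j(\int Vu_jF)^2=\int VF^2$. Green's formula gives
\[
(t_j-t_0)\int_MVu_jF=\int_MVu_jH .
\]
If $j\notin J$, then $|t_j-t_0|\geq t_0/2$. By Bessel's inequality, these $j$ contribute at most $\frac14\int VF^2$ to the Parseval sum. Therefore
\begin{equation}\label{captured}
\sum_{j\in J}\Big(\int_MVu_jF\Big)^2\gtrsim a^{r+1}.
\end{equation}

Only the even part of $u_{j,m}$ enters the integral in \eqref{captured}. As $V$ is even on the cylinder, this part is $\alpha_j\phi_j$, where $\phi_j$ is the solution of \eqref{ode} with $n=m$ which equals $\cos kx$ for $|x|\leq w$. Writing $\phi_j(w+aY)=ka\,\Phi(Y)$, we find that
\[
\Phi''+\big((ka)^2+t_jp\big)\Phi=0,\qquad\Phi(0)=0,\quad\Phi'(0)=-1 .
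\]
By Gronwall's inequality, $|\Phi|\lesssim1$ on $[0,Y_0+1]$, uniformly for $j\in J$. Hence
\[
\Big|\int_MVu_jF\Big|\lesssim|\alpha_j|\,ka\cdot a^{r+1}.
\]
Inserting this in \eqref{captured} and using $a^{r+2}E=1$, we obtain
\[
\sum_{j\in J}|\alpha_j|^2\gtrsim a^{-r-1}(ka)^{-2}\approx Ew^2/a . \qquad\qed
\]

\subsection{Proof of Lemma \ref{L:upper}}
By symmetry we may assume $0\leq x\leq b/4$. Set
\[
y=\max(x-w,0),\qquad\kappa=|E-n^2|^{\frac12},\qquad S_n(x)=\sum_{j\in J}|u_{j,n}(x)|^2 .
\]
We will prove that
\begin{align}
S_n(x)&\lesssim E\min(\kappa^{-1},E\kappa^{-3})&&\text{if }|n|\neq m,\label{offres}\\
S_n(x)&\lesssim Ea&&\text{if }|n|=m\text{ and }x\geq w.\label{onres}
\end{align}

These imply the lemma. Since $k^2\leq m$, for $|n|\neq m$ we have
\begin{equation}\label{kappa}
\kappa^2\geq m\,\big||n|-m\big|,\qquad\text{and hence}\qquad\kappa a\gtrsim1,
\end{equation}
where the second bound uses $r\geq2$. So the sum of $\kappa^{-1}$ over $|n|\leq2m$, $|n|\neq m$, is $O(1)$. The sum of $E\kappa^{-3}$ over $|n|>2m$ is also $O(1)$. Thus the modes with $|n|\neq m$ contribute $O(E)$. For $x\geq w$, the modes $n=\pm m$ are covered by \eqref{onres}. For $x\leq w$, the $m$th coefficient of $u_j-U_j$ is $\beta_j\sin kx$. Since $\beta_j=u_{j,m}(w)$, \eqref{onres} applies again, and the $(-m)$th coefficient is the complex conjugate.

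Both estimates follow by duality. Suppose that $\psi$ is continuous, compactly supported in $(-b,b)$, and
\[
-\psi''+(n^2-E)\psi=\delta_x+G ,
\]
where $G$ is bounded and has compact support in $\{V>0\}$. By \eqref{ode},
\[
u_{j,n}(x)=t_jE\int Vu_{j,n}\psi-\int u_{j,n}G .
\]
Apply Bessel's inequality for the system \eqref{orthonormal} to $\psi e^{-in\theta}$ and to $V^{-1}Ge^{-in\theta}$. Since $t_j\leq1$ on $J$, we get
\begin{equation}\label{dual}
S_n(x)\lesssim E^2\int V\psi^2+\int V^{-1}G^2 .
\end{equation}

In most cases we take $\psi$ to be a truncation of the one-sided fundamental solution
\[
\psi_0(z)=-\mathbf 1_{\{z>0\}}\frac{\sin\kappa z}{\kappa}\quad(n^2<E),\qquad
\psi_0(z)=-\mathbf 1_{\{z>0\}}\frac{\sinh\kappa z}{\kappa}\quad(n^2>E).
\]
Fix a smooth $\varphi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Suppose that $\eta,\ell>0$ satisfy
\begin{equation}\label{etaell}
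\eta\gtrsim a,\qquad0\leq\eta-y\leq\ell\lesssim\eta,\qquad w+\eta+2\ell<b ,
\end{equation}
and let
\[
\psi(x')=\psi_0(x'-x)\,\varphi\Big(\frac{x'-w-\eta}{\ell}\Big).
\]
Then $V\psi$ is supported in an interval of length at most $3\ell$, on which $V\lesssim\eta^r$. The function $G$ is supported where $\eta+\ell\leq x'-w\leq\eta+2\ell$, and there $V\gtrsim\eta^r$ by \eqref{Pbounds}. Assume also that
\begin{equation}\label{size}
|\psi_0(x'-x)|\lesssim\min(\ell,\kappa^{-1}),\qquad|\psi_0'(x'-x)|\lesssim1
\end{equation}
for $x'$ in the support of $\psi$. Then $|G|\lesssim\ell^{-1}$, and \eqref{dual} becomes
\begin{equation}\label{onesided}
S_n(x)\lesssim E^2\eta^r\ell\,\min(\ell,\kappa^{-1})^2+\eta^{-r}\ell^{-1}.
\end{equation}
In each case below, $\eta\leq b/4$ and $\ell\to0$ uniformly as $m\to\infty$. So the last condition in \eqref{etaell} holds.

\medskip
\emph{Case 1: $|n|<m$.} Let $\ell_0=(\kappa/E)^{1/(r+1)}$. As $\ell_0^{r+1}=\kappa a\cdot a^{r+1}$, \eqref{kappa} gives $\ell_0\gtrsim a$ and $\kappa\ell_0\gtrsim1$. Take
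\[
\eta=\max(y,\ell_0),\qquad\ell=\frac{\kappa}{E\eta^r}\leq\ell_0 .
\]
If $y\leq\ell_0$, then $\ell=\eta=\ell_0$ and $|\psi_0|\leq\kappa^{-1}\lesssim\ell$. If $y>\ell_0$, then $\eta=y$ and $0\leq x'-x\leq2\ell$ on the support of $\psi$. Either way \eqref{etaell} and \eqref{size} hold. Both terms in \eqref{onesided} are at most $E/\kappa$. Since $\kappa^2\leq E$, this is \eqref{offres}.

\medskip
\emph{Case 2: $|n|>m$ and $\kappa^2\leq Ey^r$.} Here $y^r\geq(\kappa a)^2a^r\gtrsim a^r$. Take $\eta=y$ and $\ell=\kappa/(Ey^r)$, so that $\ell\leq\kappa^{-1}\lesssim a\lesssim\eta$. On the support of $\psi$ we have $\kappa(x'-x)\leq2$, so \eqref{size} holds. Again \eqref{onesided} is $O(E/\kappa)$ and $\kappa^2\leq E$.

\medskip
\emph{Case 3: $|n|>m$ and $\kappa^2>Ey^r$.} We use the decaying fundamental solution instead. Let
\[
\psi(x')=\varphi_0(x')\,\frac{e^{-\kappa|x'-x|}}{2\kappa},
\]
where $\varphi_0\in C_0^\infty((-b,b))$ equals $1$ on $[-b/2,b/2]$. Then $G=O(e^{-\kappa b/4})$, and $V\gtrsim1$ on the support of $G$. Since $V(x')\leq(y+|x'-x|)^r$, \eqref{dual} gives
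\[
S_n(x)\lesssim E^2(y^r+\kappa^{-r})\kappa^{-3}+e^{-\kappa b/2}.
\]
By \eqref{kappa}, $E\kappa^{-r}=\kappa^2(\kappa a)^{-r-2}\lesssim\kappa^2$. Also $y\leq1$ and $\kappa\geq1$. Thus $E(y^r+\kappa^{-r})\lesssim\min(\kappa^2,E)$, and \eqref{offres} follows.

\medskip
\emph{Case 4: $|n|=m$ and $x\geq w$.} Now $\kappa=k$. Take
\[
\eta=\max(y,a),\qquad\ell=(E\eta^r)^{-\frac12}\leq a ,
\]
noting that $\ell=a$ when $y\leq a$. Then \eqref{etaell} holds. On the support of $\psi$ we have $0\leq x'-x\leq3\ell$, and $k\ell\leq1$, so \eqref{size} holds. Both terms in \eqref{onesided} equal $E\ell\leq Ea$. This proves \eqref{onres}, and completes the proof of the lemma and of Proposition \ref{P:step}. \qed

\section{Geodesic periods}\label{S:periods}
In this section we prove Theorem \ref{T:periods}. Let $\beta_\theta$ be the meridian of $\CC$ at angle $\theta$. It is a geodesic for every metric of revolution on $\CC$, and hence for each $g_i$ and for their limit. Fix a smooth function $\phi$, independent of $\theta$, which is supported in the interior of $\CC$ and equals $1$ on the flat cylinder of $g_1$.

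We run the iteration of \S\ref{SS:iteration} with $r_i=N_i=i+1$, so that the limit is smooth and negatively curved off $\gamma$. At the same time we construct nested closed intervals $I_i$ of angles, with nonempty interiors, starting from $I_1=[0,2\pi]$.

At the $i$th stage, take $w\in[w_0/2,w_0]$ and let $m$ be large. By \eqref{profile}, the period of $u=U+v$ with respect to $g_{i+1}$ is
\[
\int_{\beta_\theta}\phi\,u\,ds=4\pi^{-\frac32}w^{\frac12}\cos(m\theta-\theta_0)+R(\theta),\qquad R(\theta)=\int_{\beta_\theta}\phi\,v\,ds .
\]
The Cauchy--Schwarz inequality and \eqref{error} give
\[
\|R\|_{L^2(d\theta)}\lesssim\|v\|_{L^2(M)}\to0\qquad\text{as }m\to\infty,
\]
and likewise $\|u\|_{L^2(M)}\to1$. So the mean square over $I_i$ of the period of $u/\|u\|_{L^2(M)}$ is $(8\pi^{-3}+o(1))w$, which exceeds $w/9$ for large $m$. By continuity, this period is greater than $w^{1/2}/3$ in absolute value on some closed interval $I_{i+1}\subset I_i$ with nonempty interior. We take $m=m_i$ so large that, in addition, $\omega(\lambda)\leq w^{1/2}/4$ whenever $|\lambda-m_i|\leq1$.

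By the stability property in \S\ref{S:reductions}, we may now decrease $\tau_{i+1}$ so that the eigenfunction $e_{\lambda_i}$ of the limiting metric satisfies
\[
\Big|\int_{\beta_\theta}\phi\,e_{\lambda_i}\,ds\Big|\geq\frac{w^{1/2}}4\geq\omega(\lambda_i)\qquad\text{for all }\theta\in I_{i+1}.
\]
The theorem follows by taking $\beta=\beta_\theta$ with $\theta\in\bigcap_iI_i$. \qed

\begin{thebibliography}{99}
\bibitem{Hassell} A.~Hassell, \emph{Ergodic billiards that are not quantum unique ergodic}, with an appendix by the author and L.~Hillairet, Ann. of Math. \textbf{171} (2010).
\end{thebibliography}

\end{document}
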